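\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsthm,amssymb,amsmath,esint}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\udiv}{\operatorname{div}}

\title[Mean-field limit, uniformly in the volume]{The mean-field limit of a Coulomb plasma, uniformly in the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article derives the Vlasov-Poisson and Vlasov-Poisson-Fokker-Planck systems for a one-component plasma in a periodic box of arbitrary size, in dimension $d\geq3$. The only large parameter is the number $\Lambda$ of particles per Debye volume. On every finite time interval on which the limit is regular, the error is a negative power of $\Lambda$, and it does not depend on the size of the box. The result covers point charges with the exact Coulomb force and a fixed or vanishing diffusion in velocity. It also covers deterministic charges whose radius is a small negative power of $\Lambda$. With friction, and for periodic limits that relax to equilibrium, the convergence is uniform in time as well. The proof controls the non-integrable tail of the force through Amp\`ere's law and the balance of energy, and its singularity by comparing systems with $n$ and $n+1$ particles.
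\end{abstract}

\maketitle

\section{Introduction}
The Vlasov-Poisson system is expected to describe a plasma as soon as a Debye sphere contains many particles. The size of the plasma should play no role, and it is usually enormous compared with the Debye length. The classical mean-field scaling describes a narrower situation, in which all $N$ particles lie within a bounded number of Debye lengths. The purpose of this article is to remove that restriction: we prove the mean-field limit with an error that is independent of the volume.

Let $d\geq3$, and let $\Omega=(\R/L\Z)^d$ be the torus of side $L\geq1$. We consider $N$ charges in a uniform neutralizing background,
\begin{equation}\label{Npart}
\begin{split}
dX_i&=V_i\,dt,\\
dV_i&=\frac1\Lambda\sum_{j\neq i}K(X_i-X_j)\,dt-\gamma V_i\,dt+\sqrt{2\nu}\,dW_i,\qquad \Lambda=\frac N{L^d},
\end{split}
\end{equation}
where the $W_i$ are independent Brownian motions. The kernel is the exact periodic Coulomb force,
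\[
K=-\nabla\phi,\qquad -\Delta\phi=\delta_0-L^{-d},\qquad\int_\Omega\phi=0 .
\]
In these units the Debye length and the plasma frequency are of order one, and $\Lambda$ is the plasma parameter. The expected limit as $\Lambda\to\infty$ is
\begin{equation}\label{vlasov}
\begin{split}
&\partial_tf+v\cdot\nabla_xf+\udiv_v\big((E-\gamma v)f\big)=\bar\nu\,\Delta_vf,\\
&E=K*\rho,\qquad\rho=\int_{\R^d}f\,dv .
\end{split}
\end{equation}
We allow $\bar\nu\neq\nu$ in order to include the case $\nu\to0$, $\bar\nu=0$.

\begin{remark}
The usual mean-field limit corresponds to a fixed $L$. The thermodynamic limit corresponds to $L\to\infty$ at fixed $\Lambda$. After dividing space and time by $L$, System \eqref{Npart} becomes the quasi-neutral scaling on the unit torus, with Debye length $1/L$.
\end{remark}

For a fixed volume, the theory has advanced quickly. Lipschitz forces go back to \cite{BH,Dob}, and Coulomb forces with an $N$-dependent regularization were treated in \cite{Laz,LP}. Bresch, Jabin and Soler \cite{BJS} obtained the first result for the exact Coulomb force in dimension $2$, with diffusion and for short times, by weighted $L^q$ estimates on the BBGKY hierarchy. Their article is the starting point of the present one. Dimension $3$ with diffusion has since been reached: see \cite{FW}, the quantitative estimates of \cite{JW}, the uniform in time result \cite{Unif}, and the references in \cite{DJ2}. Without diffusion, the duality method of \cite{BDJ} led to the two-dimensional Coulomb case in \cite{DJ1}. He and Lin \cite{HL} recently proved the three-dimensional case on a short time interval.

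These works concern a system of fixed size, on a fixed torus or of finite total mass. Large systems raise a different difficulty, which comes from the tail of the force. Since $\|K\|_{L^1(\Omega)}$ is of order $L$, an estimate that takes the absolute value of $K$ loses a factor such as $e^{CLt}$. Moreover, when $L\to\infty$ at fixed $\Lambda$, every local anomaly occurs somewhere in the box, however unlikely it is. One cannot discard the configurations that contain a dense cluster or a hard collision. One has to show that these events do not affect the rest of the plasma, although the force has infinite range.

Less is known in this regime. For monokinetic data, modulated energy methods give combined mean-field and quasi-neutral limits \cite{HI,RS}. For data with a temperature, \cite{GI} treats a regularized force and a Debye length that vanishes very slowly with $N$. In the quantum setting, estimates that depend on the density but not on the volume were obtained in \cite{FPS} for smooth decaying potentials. To our knowledge, no volume-independent derivation of \eqref{vlasov} was known for classical Coulomb particles with a temperature.

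Our main observation is that a particle which has left the mean-field regime does not create a charge. It only displaces one, and so it acts at a distance as a dipole. By Amp\`ere's law, the change in the large-scale field is a singular integral of the current, and this operator has bounds that do not depend on $L$. The current carried by the exceptional particles is in turn controlled by their kinetic energy. That energy is small, because the regular particles and the mean field already account for almost all of the total.

At short distances we use a cavity argument, in the spirit of \cite{MPV}: we add one independent particle to the system, and we estimate the error in total variation. Several ingredients are borrowed. Absorbing a velocity derivative with the diffusion is the mechanism of \cite{Lac,BJS}. Testing against solutions of the backward equation follows \cite{BDJ}, and decoupling a few particles from the rest appears in \cite{JTT}. The Fisher information was used for singular particle systems in \cite{FHM}. The smearing of charges is Onsager's argument, as in \cite{LN}. The interpolation of a weak $L^1$ bound is familiar from \cite{BC}, and the control of trajectories on average from \cite{CD}. Finally, we tame logarithmic losses by a second-order Gronwall argument, as in \cite{LP}.

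Section \ref{results} states the result for point charges, Theorem \ref{Conv}, and its uniform in time version, Theorem \ref{Unif}. It then presents the large-scale stability estimate, Proposition \ref{stab}, and the deterministic result, Theorem \ref{Det}. Section \ref{proofs} contains the proofs.

\section{Main results}\label{results}

\subsection{The new result}
We write $z=(x,v)$, and $\fint=L^{-d}\int_\Omega$ for the spatial average. Probability densities are taken with respect to $L^{-d}dx\,dv$ in each particle, and $\|\cdot\|_{\TV}$ is the corresponding $L^1$ norm. Thus $f$ is a probability density when $\fint\rho=1$. The joint law of \eqref{Npart} is $F_N$, its $k$-particle marginal is $F_{N,k}$, and the empirical measure is
\[
\mu_t=\frac1\Lambda\sum_i\delta_{(X_i(t),V_i(t))}.
\]
It is to be compared with $f_t\,dx\,dv$, and both have mass $L^d$. For a measure $m$ on $\Omega\times\R^d$, a function $\psi(x,v)$ and a random field $U$ on $\Omega$, we set
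\[
\psi\star m\,(y)=\int\psi(y-x,v)\,dm(x,v),\qquad \|U\|_p=\Big(\E\fint|U|^p\Big)^{1/p}.
\]
The norm $\|\cdot\|_{L^p(\Omega)}$, used only for kernels, is the ordinary one, without normalization. On $\Omega$, $|x|$ denotes the distance to the origin.

A nonnegative, weakly continuous, distributional solution $f$ of \eqref{vlasov} is called \emph{admissible on $[0,T]$ with constant $A\geq2$} if $\fint\rho=1$ and, for all $t\leq T$,
\begin{equation}\label{adm}
\begin{split}
&\sup_x\int(f+|\nabla_vf|)\,dv+\sup_x|E|\leq A,\\
&\fint\!\!\int\big(e^{|v|^2/A}f+|\Delta_vf|\big)\,dv\leq A,\qquad\fint\!\!\int f_0\log f_0\,dv\leq A .
\end{split}
\end{equation}
No smallness is required, and no regularity in $x$. The bound on $\Delta_vf$ is only used when $\nu\neq\bar\nu$. Throughout the article the initial positions and velocities are independent with density $f_0$, and $\Lambda\geq3$.

\begin{theorem}\label{Conv}
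Let $d\geq3$, $T>0$ and $A\geq2$. There exists $C=C(d,T,A)$ with the following property. Let $L\geq1$, $\nu\in(0,1]$ and $\gamma,\bar\nu\in[0,1]$, and let $f$ be admissible on $[0,T]$ with constant $A$. Set
\[
\delta=\Lambda^{-1/d}\nu^{-1/2}+|\nu-\bar\nu|,\qquad\eps=C\,\delta\,\exp\big(C(\log\Lambda)^{3/4}\big).
\]
Then, for all $t\leq T$ and all $k\leq N$,
\begin{equation}\label{chaos}
\|F_N(t)-f_t\otimes F_{N,N-1}(t)\|_{\TV}\leq\eps,\qquad\|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}\leq k\,\eps .
\end{equation}
Moreover, for every measurable $\psi$ with $|\psi(x,v)|\leq\mathbf 1_{|x|\leq1}$,
\begin{equation}\label{local}
\|K\star\mu_t-E_t\|_1\leq\eps,\qquad\|\psi\star(\mu_t-f_t)\|_1\leq\eps .
\end{equation}
\end{theorem}

The point of the theorem is that $C$ does not depend on $L$. For $d=3$ and fixed $\nu=\bar\nu$, the error is $\Lambda^{-1/3+o(1)}$. The condition $\Lambda\to\infty$ cannot be relaxed, since local observables already fluctuate by $\Lambda^{-1/2}$ at time zero.

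In a large box, $k$ particles chosen at random are far apart, so the second bound in \eqref{chaos} says little by itself. The first bound is much stronger. It says that the law of one particle, given all the others, is close to $f_t$. Estimate \eqref{local} describes the plasma at the scale of the Debye length. If $f$ is $\Z^d$-periodic in $x$ and $L$ is an integer, the law of the system is invariant under $\Z^d$, and \eqref{local} then holds with the average taken over any single unit cell.

Smooth periodic data with compact support in velocity give a global classical solution of the three-dimensional Vlasov-Poisson system, with bounded velocities on bounded time intervals \cite{BR}. Such a solution is admissible on every $[0,T]$, with a constant that is independent of the integer $L$. This gives the following consequence.

\begin{corollary}\label{VP}
Let $d=3$ and $\gamma=\bar\nu=0$. Let $f_0\geq0$ be smooth, $\Z^3$-periodic in $x$ and compactly supported in $v$, with $\fint\rho_0=1$. Take $\nu=\Lambda^{-\alpha}$ with $0<\alpha<2/3$. Then, on every bounded time interval and uniformly in $L\in\mathbb N$, the point charges \eqref{Npart} converge to the solution of the Vlasov-Poisson system, in the sense of \eqref{chaos} and \eqref{local}, with
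\[
\eps=\Lambda^{-\min(\alpha,\;1/3-\alpha/2)+o(1)}.
\]
\end{corollary}

With friction, the convergence is also uniform in time. Let $\theta=\gamma/\nu>0$, and let $M(v)$ be the Gaussian probability density proportional to $e^{-\theta|v|^2/2}$. The free energy and its dissipation per unit volume are
\[
\mathcal W(f)=\fint\!\!\int f\log\frac fM+\frac\theta2\fint|E|^2,\qquad
\mathcal I(f)=\fint\!\!\int f\,\Big|\nabla_v\log\frac fM\Big|^2 .
\]

\begin{theorem}\label{Unif}
Fix $\gamma,\nu\in(0,1]$ and $\bar\nu=\nu$. Let $f$ be a $\Z^d$-periodic solution of \eqref{vlasov} that is admissible on every bounded interval. Assume that
\begin{equation}\label{relax}
\mathcal W(f_t)=\mathcal W(f_0)-\nu\int_0^t\mathcal I(f_s)\,ds,\qquad\lim_{t\to\infty}\mathcal W(f_t)=0 .
\end{equation}
Then, for every $k$ and every $\psi$ as in Theorem \ref{Conv}, the quantity
\[
\sup_{t\geq0}\Big(\|F_{N,k}(t)-f_t^{\otimes k}\|_{\TV}+\|K\star\mu_t-E_t\|_1+\|\psi\star(\mu_t-f_t)\|_1\Big)
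\]
tends to $0$ as $\Lambda\to\infty$, uniformly in $L\in\mathbb N$.
\end{theorem}

Assumption \eqref{relax} concerns the limit equation only. It is the free energy identity together with relaxation to equilibrium, for which no rate is needed. We refer to \cite{BD} for the long time behaviour of such equations.

\subsection{A stability estimate at large scales}
All our results rest on one estimate, which reduces the control of the field to the control of local observables. Fix a smooth radial probability density $\vartheta$ supported in the ball of radius $1/8$. For $0<r\leq1$, set
\[
\vartheta_r=r^{-d}\vartheta(\cdot/r),\qquad K_r=K*\vartheta_r,\qquad K^\flat=K_r*\vartheta,\qquad E^r=K_r\star\mu .
\]
We truncate velocities at a logarithmic level:
\[
\lambda=\log\Lambda,\qquad R=\sqrt{A\lambda},\qquad v_R=v\,\min(1,R/|v|).
\]
The local error $a$ and the large-scale error $b$ are
\[
\begin{split}
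a(t)=\sup_{s\leq t}\Big(&\|(K_r-K^\flat)\star(\mu_s-f_s)\|_1+R^{-1}\|(\vartheta\,v_R)\star(\mu_s-f_s)\|_1\\
&+R^{-2}\|(\vartheta\,|v_R|^2)\star(\mu_s-f_s)\|_1\Big),\\
b(t)=\|K^\flat&\star(\mu_t-f_t)\|_1 .
\end{split}
\]
The three kernels in $a$ are supported in $|x|\leq1$. We also need the excess of kinetic energy,
\[
G(t)=L^{-d}\,\E\int|v|^2\,d(\mu_t-f_t).
\]

\begin{proposition}\label{stab}
Let $f$ be admissible and let $\Lambda^{-1/d}\leq r\leq1$. Let $\mu_t=\Lambda^{-1}\sum_{i\leq n}\delta_{(X_i,V_i)}$, with $n\leq N$, where the $(X_i,V_i)$ are any continuous random paths with $\dot X_i=V_i$ that are initially independent with density $f_0$. Assume that, for some $\eta$ with $r+(N-n)/N\leq\eta\leq3$ and for all $t\leq T$,
\begin{equation}\label{energy}
G(t)+\|E^r_t\|_2^2-\|E_t\|_2^2+2\gamma\int_0^tG(s)\,ds\leq C_0\,\eta .
\end{equation}
Then, with $C$ depending only on $d$, $T$, $A$ and $C_0$,
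\begin{align}
\|E^r_t-E_t\|_1&\leq a(t)+b(t)+Cr,\label{field}\\
b(t)&\leq C\lambda^{1/2}\eta+C\int_0^t\big(\lambda^{3/2}a(s)+\lambda^{1/2}b(s)\big)\,ds .\label{large}
\end{align}
\end{proposition}

We comment on the scope of this estimate.

\smallskip
$\bullet$ {\em The dynamics.} The equation for $V_i$ enters only through the energy inequality \eqref{energy}. The proposition therefore applies with or without diffusion, and it needs no information on the exceptional particles.

\smallskip
$\bullet$ {\em The logarithms.} The factor $\lambda^{3/2}$ would be fatal in a first-order Gronwall inequality. However, $b$ acts back on $a$ only through another time integral, with a coefficient of order one. The resulting growth rate is $\lambda^{3/4}=o(\log\Lambda)$. This is why the exponent in Theorem \ref{Conv} does not deteriorate with $T$.

\smallskip
$\bullet$ {\em Sign and dimension.} Repulsion is essential in \eqref{energy}, and we have no result for gravitation. The restriction $d\geq3$ is tied to independent data. In dimension $2$, the initial field $K^\flat\star\mu_0$ of a homogeneous sample has mean square of order $\Lambda^{-1}\log L$, which is unbounded in $L$.

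\smallskip
$\bullet$ {\em Averages.} The estimates hold per unit volume. For data that are not periodic, we do not obtain a bound in each unit cell.

\subsection{The case of deterministic systems}
Without diffusion, we replace each point charge by a rigid cloud $\vartheta_r$:
\begin{equation}\label{Ndet}
\dot X_i=V_i,\qquad\dot V_i=H(t,X_i),\qquad H=\vartheta_r*E^r=(K_r*\vartheta_r)\star\mu .
\end{equation}
The self-force vanishes, since $K_r*\vartheta_r$ is odd.

\begin{theorem}\label{Det}
Let $d\geq3$ and $r=\Lambda^{-\beta}$ with $0<\beta<1/(2d)$, and set
\[
c=\min\Big(\beta,\ \frac{1-2d\beta}{4d+4}\Big).
\]
Let $f\in C^1$ solve \eqref{vlasov} with $\gamma=\bar\nu=0$. Assume that $f$ is admissible on $[0,T]$ with constant $A$, and that $|\nabla E|\leq A$. Then, for $t\leq T$ and for every $\psi$ with $|\psi|+|\nabla\psi|\leq\mathbf 1_{|x|\leq1}$, the solution of \eqref{Ndet} satisfies
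\[
\|H_t-E_t\|_1+\|\psi\star(\mu_t-f_t)\|_1\leq C\Lambda^{-c}\exp\big(C(\log\Lambda)^{3/4}\big),
\]
where $C=C(d,T,A,\beta)$ does not depend on $L$.
\end{theorem}

This applies, for every $T$, to the solutions of Corollary \ref{VP}. Each of our theorems keeps either a diffusion or a positive radius, which may vanish in the limit. We do not treat point charges without diffusion. To our knowledge, that problem remains open beyond the time interval of \cite{HL}, even for fixed $L$.

\subsection{The well-posedness of System \eqref{Npart}}\label{wp}
The energy of $n\leq N$ particles, with the same $L$ and the same coupling $1/\Lambda$, is
\[
\mathcal H_n=\frac12\sum_{i\leq n}|v_i|^2+\frac1{2\Lambda}\sum_{i\neq j}\phi(x_i-x_j).
\]
It is bounded below, it tends to $+\infty$ at collisions, and its initial expectation is finite. By It\^o's formula, the expectation of the stopped energy increases by at most $d\nu nt$. Hence collisions almost surely never occur, and \eqref{Npart} has a unique global strong solution.

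To justify our computations, we replace $\phi$ by $\chi(\phi)$. Here $\chi$ is smooth, $0\leq\chi'\leq1$, $\chi(s)=s$ for $s\leq s_0$, and $\chi$ is constant for $s\geq2s_0$. The new force $\tilde K$ is smooth, $|\tilde K|\leq|K|$, and $\tilde K=K$ outside a ball that shrinks to the origin as $s_0\to\infty$. For fixed $N$ and $T$, the two processes coincide on $[0,T]$ with probability tending to one. All estimates below are uniform for large $s_0$. We therefore prove Theorem \ref{Conv} for the smooth force, and then let $s_0\to\infty$.

\section{Proof of the main results}\label{proofs}
Constants denoted by $C$ depend only on $d$, $T$, $A$, and on $\beta$ in Subsection \ref{secdet}. In particular they never depend on $L$.

\subsection{The kernels; energy and entropy}
By scaling from the unit torus, $|\nabla^j\phi(x)|\leq C|x|^{2-d-j}$ for $j\leq3$. Consequently
\begin{equation}\label{kernel}
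|\nabla^jK_r(x)|\leq C(r+|x|)^{1-d-j}\qquad(j\leq2).
\end{equation}
The components of $K$ are harmonic away from the origin. By the mean value property, $K-K_r$ is supported in $|x|\leq r/8$, while $K_r-K^\flat$ and $K_r-K^\flat*\vartheta$ are supported in $|x|\leq3/8$. Since $d\geq3$, it follows that
\begin{equation}\label{norms}
\begin{split}
&\|K-K_r\|_{L^1(\Omega)}+\|\tilde K-K_r\|_{L^1(\Omega)}\leq Cr,\qquad\|K_r-K^\flat\|_{L^1(\Omega)}\leq C,\\
&\|K_r\|^2_{L^2(\Omega)}\leq Cr^{2-d},\qquad\|K^\flat\|_{L^2(\Omega)}\leq C .
\end{split}
\end{equation}
We often use the following remark. If $|\psi(x,v)|\leq\kappa(x)$, then
\begin{equation}\label{young}
\|\psi\star m\|_1\leq\|\kappa\|_{L^1(\Omega)}\,L^{-d}\,\E\,|m|(\Omega\times\R^d).
\end{equation}

Let $\mathsf P=\nabla\Delta^{-1}\udiv$ be the projection onto gradient fields. The continuity equation for \eqref{vlasov} gives Amp\`ere's law, $\partial_tE=-\mathsf Pj$, with $j=\int vf\,dv$. By \eqref{adm}, $j$ is bounded in $L^2$, since $|j|^2\leq\rho\int|v|^2f\,dv$. Testing \eqref{vlasov} against $|v|^2$ then yields
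\begin{equation}\label{limitenergy}
\frac d{dt}\Big(\fint\!\!\int|v|^2f+\fint|E|^2\Big)=-2\gamma\fint\!\!\int|v|^2f+2d\bar\nu .
\end{equation}

In the rest of this subsection, and in Subsections \ref{seckey}, \ref{secconv} and \ref{secunif}, we take
\[
r=\Lambda^{-1/d},\qquad\hbox{so that}\qquad\Lambda^{-1}r^{2-d}=r^2 .
\]
For $n\leq N$, let $F_n$ be the law of the system \eqref{Npart} with $n$ particles, the same $L$ and $\Lambda$, and initial law $f_0^{\otimes n}$. It should not be confused with the marginal $F_{N,n}$. The quantities attached to this system carry an index $n$. We put
\[
\eta_n=r+|\nu-\bar\nu|+\frac{N-n}N,\qquad I_n=\sum_{j\leq n}\int\frac{|\nabla_{v_j}F_n|^2}{F_n}.
\]

\begin{lemma}\label{apriori}
For every $n\leq N$, Inequality \eqref{energy} holds with $\eta=\eta_n$ and $C_0\leq C$. Moreover, for $t\leq T$,
\[
|G_n(t)|+\|E^r_n(t)\|_2\leq C,\qquad\nu\int_0^TI_n\,dt\leq CN .
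\]
\end{lemma}

\begin{proof}
Since $\Delta\phi\leq L^{-d}$, the function $\phi^r=\phi*\vartheta_r*\vartheta_r$ satisfies $\phi^r\leq\phi+Cr^2L^{-d}$. The same bound holds with $\chi(\phi)$ on the right when $s_0\geq\sup\phi^r$. We also have $\phi^r(0)\leq Cr^{2-d}$. Adding and subtracting the diagonal terms gives
\begin{equation}\label{onsager}
\frac1{\Lambda N}\sum_{i\neq j}\chi(\phi)(x_i-x_j)\geq\fint|E_n^r|^2-\frac C{\Lambda r^{d-2}}-Cr^2\geq\fint|E_n^r|^2-Cr^2 .
\end{equation}
At time zero, the expectation of the left side is at most
\[
\frac{n(n-1)}{N^2}\fint|E_0|^2\leq\fint|E_0|^2 .
\]
It\^o's formula gives
\[
\frac d{dt}\,\frac{2\,\E\mathcal H_n}N=-2\gamma L^{-d}\,\E\int|v|^2d\mu_n+2d\nu\,\frac nN .
\]
We subtract \eqref{limitenergy}, integrate in time and use \eqref{onsager}. This proves \eqref{energy}. Since $G_n\geq-C$ by \eqref{adm}, the bounds on $G_n$ and $E^r_n$ follow.

The Hamiltonian part of the flow preserves volume, so that
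\[
\int F_n\log F_n\,(t)+\nu\int_0^tI_n\,ds\leq n\fint\!\!\int f_0\log f_0+d\gamma nt .
\]
The spatial measure has total mass one. Comparing $F_n$ with the standard Gaussian, we therefore find
\[
\int F_n\log F_n\geq-\frac12\,\E\sum_i|V_i|^2-Cn\geq-CN .
\]
This gives the bound on $I_n$.
\end{proof}

\subsection{The key technical lemmas}\label{seckey}
We measure the effect of adding one particle by
\[
D_n(t)=\|F_n(t)-f_t\otimes F_{n-1}(t)\|_{\TV}.
\]
Integrating out the first particle shows that the $(n-1)$-particle marginal $F_{n,n-1}$ of $F_n$ is within $D_n$ of $F_{n-1}$. Hence
\begin{equation}\label{twoD}
\|F_n-f\otimes F_{n,n-1}\|_{\TV}\leq2D_n .
\end{equation}
The first lemma bounds $D_{n+1}$ in terms of the field of $n$ particles. The averages in its proof are taken under $f\otimes F_n$, for which the added particle is independent of the others and has bounded spatial density. No bound on the close pairs of $F_n$ is needed.

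\begin{lemma}\label{add}
If $\delta\leq1$, then for $n<N$ and $t\leq T$,
\[
D_{n+1}(t)\leq C\delta+C\int_0^t\|E_n^r(s)-E_s\|_1\,ds .
\]
\end{lemma}

\begin{proof}
Denote the added particle by $z=(x,v)$ and the others by $Z=(z_1,\dots,z_n)$. Let $\mathcal L$ be the generator of the system of $n+1$ particles, and let $\nabla_V$ be the gradient in all $n+1$ velocities. Given a smooth compactly supported $\Phi_t$ with $|\Phi_t|\leq1$, solve $(\partial_s+\mathcal L)\Phi=0$ backward on $[0,t]$. Then $|\Phi|\leq1$, and $\Phi$ has bounded derivatives.

Write $\langle U\rangle_s$ for the integral of $U(s,z,Z)$ against $f_s\otimes F_n(s)$. For $U=\Phi$ or $U=\Phi^2$, the equations for $f$ and $F_n$ give
\begin{equation}\label{dual}
\frac d{ds}\langle U\rangle_s=\langle(\partial_s+\mathcal L)U\rangle_s+\mathcal R_s(U),
\end{equation}
where
\[
\begin{split}
\mathcal R_s(U)={}&-\big\langle(\tilde K\star\mu_n-E)(x)\cdot\nabla_vU\big\rangle_s+(\bar\nu-\nu)\langle\Delta_vU\rangle_s\\
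&+\frac1\Lambda\sum_{j\leq n}\big\langle\tilde K(x-x_j)\cdot\nabla_{v_j}U\big\rangle_s .
\end{split}
\]
In the first two terms we integrate by parts in $v$. By \eqref{adm}, \eqref{norms} and \eqref{young}, their sum is bounded by
\[
C\big(\|E_n^r-E\|_1+r+|\nu-\bar\nu|\big).
\]

The last term is the reaction of the added particle on the others. We split $\tilde K=(\tilde K-K_r)+K_r$. In the singular part we integrate by parts in $v_j$, and then integrate over $z$. As $\rho\leq A$ and $\Lambda L^d=N$, this part is at most
\[
\frac AN\,\|\tilde K-K_r\|_{L^1(\Omega)}\sum_{j\leq n}\int|\nabla_{v_j}F_n|\leq Cr\Big(\frac{I_n}N\Big)^{1/2}.
\]
For the regular part, the Cauchy-Schwarz inequality gives the bound
\[
\Big(\frac{nA\,\|K_r\|^2_{L^2(\Omega)}}{\Lambda^2L^d}\Big)^{1/2}\langle|\nabla_VU|^2\rangle_s^{1/2}\leq Cr\,\langle|\nabla_VU|^2\rangle_s^{1/2}.
\]
Only the $L^2$ norm of the tail of $K$ appears here, and it is bounded uniformly in $L$.

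Let $\mathcal D=\int_0^t\langle|\nabla_V\Phi|^2\rangle_s\,ds$. We have $|\nabla_V\Phi^2|\leq2|\nabla_V\Phi|$, and $\int_0^T(I_n/N)^{1/2}ds\leq C\nu^{-1/2}$ by Lemma \ref{apriori}. For both choices of $U$ we obtain
\begin{equation}\label{rem}
\int_0^t|\mathcal R_s(U)|\,ds\leq C\delta+C\int_0^t\|E_n^r-E\|_1\,ds+Cr\,\mathcal D^{1/2}.
\end{equation}

Take first $U=\Phi^2$, for which $(\partial_s+\mathcal L)U=2\nu|\nabla_V\Phi|^2$. Then \eqref{dual}, \eqref{rem} and Lemma \ref{apriori} give
\[
2\nu\mathcal D\leq C+Cr\mathcal D^{1/2}.
\]
Since $r^2/\nu\leq\delta^2\leq1$, it follows that $\nu\mathcal D\leq C$, and so $r\mathcal D^{1/2}\leq C\delta$.

Take now $U=\Phi$. Because $F_{n+1}(0)=f_0\otimes F_n(0)$, we have $\langle\Phi\rangle_0=\int\Phi_t\,F_{n+1}(t)$. Therefore
\[
\int\Phi_t\,\big(f_t\otimes F_n(t)-F_{n+1}(t)\big)=\int_0^t\mathcal R_s(\Phi)\,ds .
\]
We conclude by \eqref{rem}, taking the supremum over $\Phi_t$.
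\end{proof}

The second lemma is a law of large numbers. It is essential for us that the bound is linear in $D_n$.

\begin{lemma}\label{lln}
Let $\psi$ be scalar or vector valued, with $|\psi(x,v)|\leq\kappa(x)$. For $2\leq n\leq N$,
\[
\|\psi\star(\mu_n-f)\|_1\leq\Big(2D_n+\frac{N-n}N\Big)\|\kappa\|_{L^1(\Omega)}+C\Lambda^{-1/2}\|\kappa\|_{L^2(\Omega)} .
\]
\end{lemma}

\begin{proof}
Put $S=\psi\star(\mu_n-f)$ and $\bar\psi=\psi\star f$. Let $S'=S-\Lambda^{-1}\psi(\cdot-X_1,V_1)$, which is a function of the particles $2,\dots,n$. For $\alpha>0$, the map $\sigma(S)=S/\sqrt{|S|^2+\alpha^2}$ is bounded by $1$, is $\alpha^{-1}$-Lipschitz, and satisfies $|S|\leq S\cdot\sigma(S)+\alpha$. By exchangeability,
\[
\|S\|_1\leq\alpha+\frac n\Lambda\,\E\fint\psi(y-X_1,V_1)\cdot\sigma(S(y))\,dy-\E\fint\bar\psi\cdot\sigma(S).
\]
We replace $\sigma(S)$ by $\sigma(S')$ in both integrals. The first replacement costs at most $\|\kappa\|_{L^2(\Omega)}^2/(\Lambda\alpha)$. Since $|\bar\psi|\leq A\|\kappa\|_{L^1(\Omega)}$, the second costs at most
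\[
\frac{A\,\|\kappa\|^2_{L^1(\Omega)}}{L^d\Lambda\alpha}\leq\frac{A\,\|\kappa\|^2_{L^2(\Omega)}}{\Lambda\alpha}.
\]
The random variable $\frac n\Lambda\fint\psi(y-X_1,V_1)\cdot\sigma(S'(y))\,dy$ is bounded by $\|\kappa\|_{L^1(\Omega)}$. By \eqref{twoD}, its expectation is within $2D_n\|\kappa\|_{L^1(\Omega)}$ of its expectation under $f\otimes F_{n,n-1}$. The latter equals
\[
\frac nN\,\E\fint\bar\psi\cdot\sigma(S').
\]
This cancels the last integral, up to $\frac{N-n}N\fint|\bar\psi|\leq\frac{N-n}N\|\kappa\|_{L^1(\Omega)}$. It remains to choose $\alpha=\Lambda^{-1/2}\|\kappa\|_{L^2(\Omega)}$.
\end{proof}

\subsection{Proof of Proposition \ref{stab}}
Here $r$ is any number in $[\Lambda^{-1/d},1]$. We write
\[
E^r-E=(K_r-K^\flat)\star(\mu-f)+K^\flat\star(\mu-f)+(K_r-K)*\rho .
\]
The last term is bounded by $Cr$, by \eqref{norms} and \eqref{adm}. This proves \eqref{field}. Since $G\geq-C$, Inequality \eqref{energy} also gives $\|E^r_t\|_2\leq C$.

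\medskip\noindent 1) {\em The energy of the fast particles.} Let
\[
\mathcal T(t)=L^{-d}\,\E\int\big(|v|^2-|v_R|^2\big)\,d\mu_t\geq0 .
\]
We have $|v|^2-|v_R|^2=(|v|^2-R^2)_+\leq Ae^{(|v|^2-R^2)/A}$ and $e^{R^2/A}=\Lambda$. So the corresponding quantity for $f$ is at most $A^2/\Lambda$. The spatial average of $(\vartheta|v_R|^2)\star(\mu-f)$ is $L^{-d}\int|v_R|^2\,d(\mu-f)$. Hence
\[
|G(s)-\mathcal T(s)|\leq R^2a(t)+A^2/\Lambda\qquad\hbox{for }s\leq t .
\]
For the field energy we use
\[
\|E^r\|_2^2-\|E\|_2^2\geq2\,\E\fint E\cdot(E^r-E)\geq-2A\|E^r-E\|_1 .
\]
We insert both bounds in \eqref{energy}, drop the nonnegative term $2\gamma\int_0^t\mathcal T$, and use \eqref{field}. As $\Lambda^{-1}\leq r\leq\eta$, we obtain
\begin{equation}\label{tail}
\mathcal T(t)\leq C\big(R^2a(t)+b(t)+\eta\big).
\end{equation}

\medskip\noindent 2) {\em The current.} We have $|v-v_R|\leq(|v|^2-|v_R|^2)/(2R)$. By \eqref{young} and \eqref{tail},
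\begin{equation}\label{current}
\|(\vartheta\,v)\star(\mu_t-f_t)\|_1\leq R\,a(t)+\frac{\mathcal T(t)+A^2/\Lambda}{2R}\leq CR\,a(t)+\frac CR\big(b(t)+\eta\big).
\end{equation}

\medskip\noindent 3) {\em Amp\`ere's law.} Both $\mu$ and $f$ satisfy the continuity equation. Therefore
\[
U:=K^\flat\star(\mu_t-f_t)-K^\flat\star(\mu_0-f_0)=-\mathsf PJ,
\]
where
\[
J=\vartheta_r*\int_0^t(\vartheta\,v)\star(\mu_s-f_s)\,ds .
\]
The entries of $\mathsf P$ are second-order Riesz transforms. On the unit torus they satisfy the Calder\'on-Zygmund weak type inequality $|\{|\mathsf PJ|>u\}|\leq C_d\,u^{-1}\int|J|$ for all $u>0$; see \cite{Stein,SW}. The operator $\mathsf P$ commutes with dilations, so the same inequality holds on $\Omega$ with the same constant. Taking expectations, we get
\[
\E\fint\mathbf 1_{|U|>u}\leq\min\Big(1,\ \frac{C\|J\|_1}u,\ \frac{\|U\|_2^2}{u^2}\Big).
\]
Here $\|U\|_2\leq C$, because $K^\flat\star\mu=\vartheta*E^r$ and $K^\flat\star f=\vartheta*\vartheta_r*E$. We integrate in $u$, using the three bounds on $(0,\Lambda^{-1})$, $(\Lambda^{-1},\Lambda)$ and $(\Lambda,\infty)$ respectively. This yields
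\begin{equation}\label{CZ}
\|U\|_1\leq C\Lambda^{-1}+C\lambda\|J\|_1 .
\end{equation}

At time zero the particles are independent. The mean of $K^\flat\star(\mu_0-f_0)$ is $(n/N-1)K^\flat*\rho_0$, and its variance, averaged in space, is at most $\|K^\flat\|^2_{L^2(\Omega)}/\Lambda$. Thus
\[
b(0)\leq C\,\frac{N-n}N+C\Lambda^{-1/2}\leq C\eta .
\]
Since $b(t)\leq b(0)+\|U\|_1$ and $R=\sqrt{A\lambda}$, Inequalities \eqref{current} and \eqref{CZ} give \eqref{large}. \qed

\subsection{Proof of Theorem \ref{Conv}}\label{secconv}
The left sides of \eqref{chaos} and \eqref{local} are bounded by a constant, by Lemma \ref{apriori}, \eqref{norms} and \eqref{young}. We may therefore assume that $\delta\leq1$. Let $D_n^*(t)=\sup_{s\leq t}D_n(s)$.

We apply Lemma \ref{lln} to the three kernels that define $a_n$. By \eqref{norms} and the identity $\Lambda^{-1}r^{2-d}=r^2$, we get
\begin{equation}\label{aD}
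a_n(t)\leq C\big(D_n^*(t)+\eta_n\big).
\end{equation}
Proposition \ref{stab} applies, by Lemma \ref{apriori}. Together with Lemma \ref{add} and \eqref{aD}, it gives, for $3\leq n\leq N$,
\[
\begin{split}
D_n^*(t)&\leq C(\delta+\eta_{n-1})+C\int_0^t\big(D_{n-1}^*+b_{n-1}\big)\,ds,\\
b_n(t)&\leq C\lambda^{3/2}\eta_n+C\int_0^t\big(\lambda^{3/2}D_n^*+\lambda^{1/2}b_n\big)\,ds .
\end{split}
\]
Set $Y_n=D_n^*+\lambda^{-3/4}b_n$. Since $\eta_{n-1}\leq\delta+(N-n+1)/N$, we obtain the hierarchy
\begin{equation}\label{hier}
Y_n(t)\leq C\lambda^{3/4}\Big(\delta+\frac{N-n+1}N\Big)+C\lambda^{3/4}\int_0^t(Y_n+Y_{n-1})\,ds .
\end{equation}
At its lower end we only use the trivial bound $Y_2\leq C$. Let
\[
Y=\max_{2\leq n\leq N}2^{n-N}Y_n .
\]
We have $2^{n-N}(N-n+1)\leq1$, $2^{2-N}\leq C/N$ and $1/N\leq\delta$. Hence \eqref{hier} implies
\[
Y(t)\leq C\lambda^{3/4}\delta+C\lambda^{3/4}\int_0^tY\,ds .
\]
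By Gronwall's lemma,
\[
D_N^*(t)+b_N(t)\leq C\delta\exp(C\lambda^{3/4})\qquad\hbox{for }t\leq T .
\]

The first bound in \eqref{chaos} now follows from \eqref{twoD}. Integrating it over $N-k$ of the last $N-1$ particles gives $\|F_{N,k}-f\otimes F_{N,k-1}\|_{\TV}\leq\eps$, and the second bound follows by induction on $k$. The first bound in \eqref{local} follows from \eqref{field}, \eqref{aD} and $\|(K-K_r)\star\mu\|_1\leq Cr$. The second follows from Lemma \ref{lln}.

For fixed $N$, all these quantities pass to the limit $s_0\to\infty$. Indeed, the laws converge in total variation, and the spatial averages in \eqref{local} are bounded functions of the configuration. \qed

\subsection{Proof of Theorem \ref{Unif}}\label{secunif}
In this subsection, constants may depend on $\gamma$, $\nu$ and $k$, but not on time. Let
\[
h_N(t)=\frac1N\int F_N\log\frac{F_N}{M^{\otimes N}} .
\]
For the smooth force, consider the sum of $h_N$ and $\theta/N$ times the expected potential energy. Its initial value is at most $\mathcal W(f_0)$. It decreases at the rate
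\[
\frac\nu N\sum_j\int F_N\Big|\nabla_{v_j}\log\frac{F_N}{M^{\otimes N}}\Big|^2\geq\nu\,\mathcal I(F_{N,1}),
\]
where the inequality follows from convexity. By \eqref{onsager}, we deduce that for all $t\geq0$,
\begin{equation}\label{free}
h_N(t)+\frac\theta2\|E^r_t\|_2^2+\nu\int_0^t\mathcal I(F_{N,1}(s))\,ds\leq\mathcal W(f_0)+Cr^2 .
\end{equation}
Each term on the left is lower semicontinuous, so \eqref{free} also holds for the exact force.

Take any sequence of systems with $\Lambda\to\infty$ and $L\in\mathbb N$. Fix $\tau>0$, and choose $t_0$ with $\mathcal W(f_{t_0})\leq\tau$. Theorem \ref{Conv} gives the conclusion on $[0,t_0]$.

The density $F_{N,1}$ is $\Z^d$-periodic, and by Theorem \ref{Conv} it converges to $f$ in $L^1$ of the unit cell at each time. The lower semicontinuity of $\mathcal I$, Fatou's lemma and \eqref{relax} give
\[
\liminf\ \nu\int_0^{t_0}\mathcal I(F_{N,1})\,ds\geq\mathcal W(f_0)-\tau .
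\]
By \eqref{free}, far enough along the sequence we have
\[
h_N(t)+\frac\theta2\|E_t^r\|_2^2\leq2\tau\qquad\hbox{for all }t\geq t_0 .
\]

Let $t\geq t_0$. The superadditivity of the relative entropy and Pinsker's inequality give $\|F_{N,k}-M^{\otimes k}\|_{\TV}\leq C\sqrt\tau$. We also have $\|K\star\mu_t\|_1\leq C\sqrt\tau+Cr$.

Next consider $B=\fint|\psi\star(\mu-M)|$. Its expectation under $M^{\otimes N}$ is at most $C\Lambda^{-1/2}$, and changing one particle changes $B$ by at most $C/N$. By the bounded differences inequality, the centered variable $B$ has Laplace transform at most $\exp(Cu^2/N)$ at each $u>0$ under $M^{\otimes N}$. The entropy inequality then gives
\[
\E B\leq C\Lambda^{-1/2}+\inf_{u>0}\Big(\frac{Nh_N}u+\frac{Cu}N\Big)\leq C\Lambda^{-1/2}+C\sqrt\tau .
\]
Finally $\mathcal W(f_t)\leq\tau$, so that $\|f_t-M\|_{\TV}+\|E_t\|_1\leq C\sqrt\tau$. All three errors in the statement are therefore at most $C\sqrt\tau+o(1)$, uniformly for $t\geq t_0$. Since $\tau$ is arbitrary, the theorem follows. \qed

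\subsection{Proof of Theorem \ref{Det}}\label{secdet}
Now $r=\Lambda^{-\beta}$ and $n=N$. The dynamics \eqref{Ndet} conserves $L^{-d}\int|v|^2d\mu+\fint|E^r|^2$. By independence,
\[
\|E_0^r\|_2^2\leq\|E_0\|_2^2+C\Lambda^{-1}r^{2-d}\leq\|E_0\|_2^2+Cr^2 .
\]
With \eqref{limitenergy}, this gives \eqref{energy} with $\eta=r$. So Proposition \ref{stab} applies, and the quantities to be estimated are bounded. We may then assume that $\Lambda$ is large. Note also that
\begin{equation}\label{HE}
\|H-E\|_1\leq a+b+Cr .
\end{equation}

It remains to bound $a$. Let $\mathcal Z_t=(\mathcal X_t,\mathcal V_t)$ be the flow of the random smooth field $(v,H)$. It preserves volume and transports $\mu_0$ to $\mu_t$. We compare each particle with nearby test particles that follow the same flow.

\medskip\noindent 1) {\em Matching the initial data.} Let $\ell=r\Lambda^{-2c}$, and partition phase space into cubes $Q$ with side between $\ell/2$ and $\ell$. Each $\mu_0(Q)$ has mean $f_0(Q)$ and variance at most $f_0(Q)/\Lambda$. At most $CL^dR^d\ell^{-2d}$ cubes meet $\{|v|\leq R\}$, and the others have total $f_0$-mass at most $AL^d/\Lambda$. By the Cauchy-Schwarz inequality and the choice of $c$,
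\[
L^{-d}\sum_Q\E|\mu_0(Q)-f_0(Q)|\leq C\Big(\frac{R^d}{\Lambda\ell^{2d}}\Big)^{1/2}+\frac C\Lambda\leq C\Lambda^{-c}.
\]
Define, omitting the cubes with zero denominator,
\[
\pi(dz',dz)=\sum_Q\frac{\mu_0|_Q(dz')\,f_0|_Q(dz)}{\max(\mu_0(Q),f_0(Q))}.
\]
Its marginals are at most $\mu_0$ and $f_0$. It is supported on $|z'-z|\leq C\ell$, and its expected mass is at least $L^d(1-C\Lambda^{-c})$.

\medskip\noindent 2) {\em Test particles with bounded density.} Set
\[
w_t(z)=\min_{s\leq t}f_s(\mathcal Z_sz)\leq f_0(z).
\]
For each $s\leq t$, the image of $w_t\,dz$ under $\mathcal Z_s$ is at most $f_s$. Along the flow, the derivative of $f_s(\mathcal Z_sz)$ is $(H-E)\cdot\nabla_vf_s$. Since the flow preserves volume,
\begin{equation}\label{loss1}
L^{-d}\,\E\int(f_0-w_t)\,dz\leq A\int_0^t\|H-E\|_1\,ds .
\end{equation}

\medskip\noindent 3) {\em Test particles with small expansion.} We have
\[
\nabla H=\vartheta_r*\vartheta_r*\nabla E+\vartheta_r*\big(\nabla K_r\star(\mu-f)\big).
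\]
Therefore $\sup_{|y-x|\leq r}|\nabla H(s,y)|\leq A+g(s,x)$, where
\[
g(s,x)=Cr^{-d}\int_{|y-x|\leq2r}|\nabla K_r\star(\mu_s-f_s)|(y)\,dy .
\]
Call $z$ \emph{good at time $t$} if $\int_0^tg(s,\mathcal X_sz)\,ds\leq c\lambda$. Suppose that $z$ is good and that $|z'-z|\leq C\ell$. As long as the two trajectories stay within distance $r$, Gronwall's lemma gives
\[
|\mathcal Z_sz'-\mathcal Z_sz|\leq C\ell\,e^{(1+A)T}\Lambda^c=:\zeta,\qquad\zeta\leq Cr\Lambda^{-c}.
\]
For large $\Lambda$ we have $\zeta<r$, so this bound holds on all of $[0,t]$. By Markov's inequality, Step 2 and $\rho\leq A$,
\begin{equation}\label{loss2}
L^{-d}\,\E\int_{\{z\ \rm not\ good\}}w_t\,dz\leq\frac A{c\lambda}\int_0^t\|g\|_1\,ds .
\end{equation}

\medskip\noindent 4) {\em Closing the estimate.} Multiply $\pi$ by $w_t(z)/f_0(z)$, restrict it to the points $z$ that are good at time $t$, and transport both variables by $\mathcal Z_t$. The resulting measure $\pi_t$ has marginals at most $\mu_t$ and $f_t$, and it is supported on pairs at distance at most $\zeta$. Let $m(t)=1-L^{-d}\,\E|\pi_t|$ be the missing mass per unit volume, which is nondecreasing in $t$. Step 1, \eqref{HE}, \eqref{loss1} and \eqref{loss2} give
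\begin{equation}\label{mass}
m(t)\leq C\Lambda^{-c}+C\int_0^t\big(a+b+\lambda^{-1}\|g\|_1\big)\,ds .
\end{equation}

For a Lipschitz function $\psi$, let $\kappa(x)=\sup_v|\psi(x,v)|$ and $\kappa'(x)=\sup_{|y-x|\leq r,\,v}|\nabla\psi(y,v)|$. We treat the matched and the unmatched mass separately, and use \eqref{young} for the latter. This gives
\begin{equation}\label{match}
\|\psi\star(\mu_t-f_t)\|_1\leq2\|\kappa\|_{L^1(\Omega)}\,m(t)+\zeta\,\|\kappa'\|_{L^1(\Omega)} .
\end{equation}
For the three kernels in $a$, divided by their powers of $R$, we have $\|\kappa\|_{L^1(\Omega)}\leq C$ and $\|\kappa'\|_{L^1(\Omega)}\leq C\lambda$, by \eqref{kernel}. Since $\lambda r\leq C$, it follows that
\[
a\leq C(m+\Lambda^{-c}).
\]
For $\psi=\nabla(K_r-K^\flat*\vartheta)$, these two norms are at most $C\lambda$ and $C/r$. The remaining part of $\nabla K_r$ is $\nabla\vartheta*K^\flat$, and it contributes at most $Cb$. Thus
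\[
\|g\|_1\leq C\|\nabla K_r\star(\mu-f)\|_1\leq C(\lambda m+\Lambda^{-c}+b).
\]
The factor $\lambda$ cancels the factor $\lambda^{-1}$ in \eqref{mass}. With \eqref{large}, we arrive at
\[
\begin{split}
m(t)&\leq C\Lambda^{-c}+C\int_0^t(m+b)\,ds,\\
b(t)&\leq C\lambda^{3/2}\Lambda^{-c}+C\int_0^t\big(\lambda^{3/2}m+\lambda^{1/2}b\big)\,ds .
\end{split}
\]
Gronwall's lemma, applied to $m+\lambda^{-3/4}b$, gives $m+b\leq C\Lambda^{-c}\exp(C\lambda^{3/4})$. The theorem now follows from \eqref{HE} and \eqref{match}. \qed

\end{document}
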